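\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{NN}[thm]{}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\CA}{$C^*$-algebra}

\begin{document}

\title{Homotopy Classification of Simple Nuclear $\JS$-stable $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a unital separable nuclear \CA\ and let $B$ be a unital \CA\
which absorbs the Jiang--Su algebra $\JS$. We prove that two full unital
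homomorphisms from $A$ to $B$ are homotopic, up to an inner automorphism of
$B$, if and only if they have the same class in $KK(A,B)$. The Universal
Coefficient Theorem is not assumed, and $B$ need not be simple or nuclear.

We use this to classify, up to homotopy equivalence, the finite unital
separable simple nuclear $\JS$-stable \CA s which satisfy the UCT. Two such
algebras are homotopy equivalent if and only if there is a unit-preserving
isomorphism of their $K$-groups which is compatible with continuous affine
maps between the trace simplices in both directions. These two maps need
not be invertible. In particular, every such algebra with the $K$-theory
of $\JS$ is homotopy equivalent to $\JS$, whatever its traces. On the other
hand, there are continuum many homotopy types with the same ordered
$K$-theory and the same trace simplex.
\end{abstract}

\maketitle

\section{Introduction}

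Let $A$ and $B$ be unital \CA s and let $\phi,\psi:A\to B$ be unital
homomorphisms. If $\phi$ and $\psi$ are homotopic, then $[\phi]=[\psi]$ in
$KK(A,B)$. When does the converse hold? And when are $A$ and $B$ homotopy
equivalent? Questions of this kind go back to the shape theory of Effros
and Kaminker \cite{EK} and of Blackadar \cite{Bl}. For commutative algebras
they contain all of unstable homotopy theory. For simple algebras one may
hope for a complete answer.

In the purely infinite case the answer is part of the Kirchberg--Phillips
theorem. Unital homomorphisms between Kirchberg algebras with the same
$KK$-class are asymptotically unitarily equivalent \cite{P}, and hence
homotopic up to an inner automorphism. This route is closed when $B$ is
finite. An asymptotic unitary equivalence preserves traces, as well as
determinant and rotation data (see \cite{L2}), and a homotopy need not
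preserve any of these.

In the finite case, homotopy classes of maps between homogeneous algebras
were studied by Dadarlat and N\'emethi \cite{DN}, and homotopy classes of
asymptotic morphisms by Dadarlat and Loring \cite{DL}. Lin \cite{L1} showed
that $KL$ classifies unital homomorphisms from $C(X)$ into a simple \CA\ of
tracial rank zero up to approximate homotopy, for a connected finite CW
complex $X$. As for the algebras themselves, Schafhauser \cite{S} proved
that two unital separable simple nuclear $\JS$-stable \CA s in which
projections separate traces are homotopy equivalent only if they are
isomorphic. This leaves open the homotopy classification for general trace
simplices, which is the problem we solve here under the UCT.

Our first result concerns homomorphisms. Suppose that $A$ is separable and
nuclear, that $B\cong B\otimes\JS$, and that $\phi$ and $\psi$ are full.
We prove (Theorem \ref{MT1}) that
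\begin{equation}\label{i1}
[\phi]=[\psi]\ \text{ in } KK(A,B)
\quad\Longleftrightarrow\quad
\phi\simeq \Ad v\circ\psi\ \text{ for some unitary } v\in B.
\end{equation}
Here $\simeq$ denotes a homotopy of genuine homomorphisms with exactly the
given endpoints. We do not assume the UCT, and nothing is assumed about
the ideals or the traces of $B$. The unitary $v$ may be omitted if
$K_1(B)=0$, but not in general.

Now let $A$ and $B$ be finite unital separable simple nuclear $\JS$-stable
\CA s which satisfy the UCT. We prove (Theorem \ref{MT2}) that they are
homotopy equivalent if and only if there are isomorphisms
$\alpha_i:K_i(A)\to K_i(B)$ ($i=0,1$) with $\alpha_0([1_A])=[1_B]$, and
continuous affine maps $\gamma:T(B)\to T(A)$ and $\gamma':T(A)\to T(B)$,
such that
\begin{equation}\label{i2}
\langle\gamma(\tau),x\rangle=\langle\tau,\alpha_0(x)\rangle
\quad\text{and}\quad
\langle\gamma'(\sigma),\alpha_0(x)\rangle=\langle\sigma,x\rangle
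\end{equation}
for all $x\in K_0(A)$, $\tau\in T(B)$ and $\sigma\in T(A)$. If one also
required $\gamma'=\gamma^{-1}$, this would be the condition for isomorphism
in the Elliott classification. So a homotopy equivalence can forget a great
deal about traces: if $K_0$ has a unique state, it forgets them completely
(\ref{C1}). One might then expect ordered $K$-theory to be a complete
homotopy invariant. We show in \ref{EX} that this fails, even for
$K_0=\Z^3$ and $K_1=0$.

The proof of (\ref{i1}) starts from a theorem of Dadarlat and Eilers
\cite{DE1,DE2}, by which $\phi$ and $\psi$ become asymptotically unitarily
equivalent after infinitely many copies of $\phi$ are added to both. With
finitely many copies one only gets a path of approximate homomorphisms, and
the number of copies grows as the error shrinks. However, a homotopy gives
back the added summand unchanged at its end. In a large matrix algebra one
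can therefore change the diagonal entries one at a time, and use the same
summand again and again. We show that this can be done coherently over a
dimension drop algebra. The use of such algebras to obtain cancellation is
due to Jiang \cite{J}, and their use to join two constructions made in
coprime matrix sizes is due to Winter \cite{W}.

When this procedure is applied to a universal example, it yields a single
homomorphism which shrinks the added summand. Being a homomorphism, it
increases no error. It can therefore be applied infinitely often, and the
resulting approximate homotopies converge to an exact one.

The paper is arranged as follows.

In Section 2, we fix notation and state the known results which are used.

In Section 3, we prove a cancellation theorem for homotopies.

In Section 4, we turn a stable asymptotic unitary equivalence into an exact
homotopy in a finite matrix algebra.

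In Section 5, we prove (\ref{i1}).

In Section 6, we classify the algebras up to homotopy equivalence and give
examples.

In Section 7, we comment on what is and what is not covered.

\section{Conventions and known results}

\begin{NN}\label{conv}
Homomorphisms are $*$-homomorphisms, and spaces of maps carry the
point-norm topology. For $\phi,\psi:A\to B$ we write $\phi\simeq\psi$ if
there is a homomorphism $A\to C([0,1],B)$ with endpoints $\phi$ and $\psi$.
Equivalently, $\phi$ and $\psi$ are joined by a path of homomorphisms. If
$\phi$ is unital, so is every map on the path. We put $\Ad u(b)=ubu^*$.

We write $n\phi:A\to M_n(B)$ for the direct sum of $n$ copies of $\phi$,
and $\phi^\infty:A\to M(B\otimes\K)$ for the direct sum of infinitely many.
A permutation of direct summands is implemented by a scalar unitary matrix,
so it does not change the homotopy class. We use this without comment.

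A unital homomorphism $\phi:A\to B$ is \emph{full} if $\phi(a)$ generates
$B$ as a closed ideal for every $a\neq0$. This is automatic if $A$ is
simple. It is equivalent to injectivity if $B$ is simple.
\end{NN}

\begin{NN}\label{Z}
For positive integers $p$ and $q$, let
$$
Z_{p,q}=\{f\in C([0,1],M_p\otimes M_q): f(0)\in M_p\otimes1,\
f(1)\in 1\otimes M_q\}.
$$
We need the following facts about the Jiang--Su algebra.

(1) If $p$ and $q$ are coprime, then $Z_{p,q}$ embeds unitally in $\JS$.
Moreover, $\JS\cong\JS\otimes\JS\cong\JS^{\otimes\infty}$
(\cite{JS}, \cite{R}).

(2) If $B$ is unital and $\JS$-stable, then every element of $K_1(B)$ is
the class of a unitary in $B$ (\cite{J}).

(3) Let $B$ be unital and $\JS$-stable, and let $\phi,\psi:A\to M_n(B)$ be
homomorphisms. If $\phi\otimes1_\JS\simeq\psi\otimes 1_\JS$, then
$\phi\simeq\psi$.

To see (3), let $\mu:\JS\otimes\JS\to\JS$ be an isomorphism. By
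\cite[Theorem 2.2]{DW}, the map $z\mapsto\mu(z\otimes1)$ is the pointwise
limit of $\Ad w_t$ for a continuous path of unitaries $(w_t)_{t\ge0}$ with
$w_0=1$. So it is homotopic to $\id_\JS$. Now write $B=B_0\otimes\JS$ and
compose the given homotopy with $\id_{M_n(B_0)}\otimes\mu$.
\end{NN}

\begin{NN}\label{DE}
The following is due to Dadarlat and Eilers.

\emph{Let $A$ be a unital separable nuclear \CA, let $B$ be a unital \CA,
and let $\phi,\psi:A\to B$ be unital homomorphisms with $[\phi]=[\psi]$ in
$KK(A,B)$. Suppose that $\phi$ is full. Then there is a norm-continuous
path of unitaries $(v_s)_{s\ge0}$ in $1+B\otimes\K$ such that}
\begin{equation}\label{asy}
\lim_{s\to\infty}\|v_s(\psi\oplus\phi^\infty)(a)v_s^*-\phi^\infty(a)\|=0
\quad\text{for all } a\in A.
\end{equation}

Indeed, $\phi^\infty$ is unitally absorbing by \cite[Theorem 2.22]{DE2}
and the nuclearity of $A$. One then applies \cite[Theorem 3.12]{DE1} to the
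Cuntz pair $(\psi\oplus\phi^\infty,\phi\oplus\phi^\infty)$, whose class is
zero. This gives unitaries in $\C1+B\otimes\K$, and we divide them by their
scalar parts.
\end{NN}

\begin{NN}\label{class}
We call a \CA\ \emph{classifiable} if it is unital, separable, simple,
nuclear and $\JS$-stable and satisfies the UCT. Let $A$ be finite and
classifiable. Denote by $T(A)$ its tracial state space, and by
$\langle\tau,x\rangle$ the pairing of $\tau\in T(A)$ with $x\in K_0(A)$.
The pairing defines a continuous affine map
$$
r_A:T(A)\to S(K_0(A))
$$
into the state space of $(K_0(A),K_0(A)_+,[1_A])$. This map is surjective
(\cite{BR}, \cite{H}).

Let $B$ be another such algebra. A continuous affine map
$\gamma:T(B)\to T(A)$ is \emph{compatible} with a homomorphism
$\alpha_0:K_0(A)\to K_0(B)$ if
$\langle\gamma(\tau),x\rangle=\langle\tau,\alpha_0(x)\rangle$ for all
$\tau$ and $x$. The following three results are used only in Sections 6
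and 7.

(1) Let $\alpha_i:K_i(A)\to K_i(B)$ ($i=0,1$) be homomorphisms with
$\alpha_0([1_A])=[1_B]$, and let $\gamma$ be compatible with $\alpha_0$.
Then some unital homomorphism $A\to B$ induces $\alpha_0$, $\alpha_1$ and
$\gamma$ (\cite[Theorems 3.9 and 9.3]{CGSTW}).

(2) If $\alpha_0$, $\alpha_1$ and $\gamma$ in (1) are bijective, then they
are induced by an isomorphism (\cite{CGSTW}).

(3) Let $(G_0,u)$ be a countable simple weakly unperforated ordered group
with order unit, let $G_1$ be a countable abelian group, let $\Delta$ be a
metrizable Choquet simplex, and let $r:\Delta\to S(G_0)$ be a continuous
affine surjection. Then $(G_0,u,G_1,\Delta,r)$ is isomorphic to
$(K_0(A),[1_A],K_1(A),T(A),r_A)$ for some finite classifiable $A$
(\cite{E}, \cite{GLN}).
\end{NN}

\section{Cancellation for homotopies}

There is no nuclearity or fullness assumption in this section or the next.

\begin{thm}\label{canc}
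Let $A$ and $C$ be unital \CA s and let $\phi,\psi:A\to C$ be unital
homomorphisms. Suppose that, for some integer $R\ge1$,
\begin{equation}\label{c1}
\phi\oplus R\phi\simeq\psi\oplus R\phi
\quad\text{and}\quad
\phi\oplus R\psi\simeq\psi\oplus R\psi .
\end{equation}
Then $\phi\otimes1_\JS\simeq\psi\otimes1_\JS$ as maps from $A$ to
$C\otimes\JS$.
\end{thm}

\begin{proof}
Put $L=2R$. Starting from $L\phi$, replace the copies of $\phi$ by $\psi$
one at a time. Use the first relation in (\ref{c1}) for the first $R$ steps
and the second for the remaining $R$ steps. This gives a path $g$ from
$L\phi$ to $L\psi$. Let $\bar g$ be the reversed path. Fix also a path $h$
from $\phi\oplus L\phi$ to $\psi\oplus L\phi$. Let $h'$ be the
concatenation
\begin{equation}\label{c2}
\phi\oplus L\psi\ \xrightarrow{\ \phi\oplus\bar g\ }\ \phi\oplus L\phi\
\xrightarrow{\ h\ }\ \psi\oplus L\phi\
\xrightarrow{\ \psi\oplus g\ }\ \psi\oplus L\psi .
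\end{equation}

Let $I$ be a finite set and let $M_I$ be the algebra of operators on
$\ell^2(I)$, with standard basis $(\delta_i)$. For $S\subset I$, let
$e_S\in M_I$ be the projection onto $\ell^2(S)$, and define
$$
\theta_S(a)=\phi(a)\otimes(1-e_S)+\psi(a)\otimes e_S\in C\otimes M_I .
$$
Call two paths of unital homomorphisms $A\to C\otimes M_I$
\emph{equivalent} if they are homotopic with fixed endpoints. We use the
following observation several times.

\smallskip
$(*)$ Suppose that $m$ paths take place in mutually orthogonal blocks of
$M_I$, and that a fixed homomorphism is given on the complementary block.
Then running the $m$ paths simultaneously, or one after another in any
order, gives equivalent paths.
\smallskip

This holds because the direct sum of the $m$ paths is a continuous map on
the cube $[0,1]^m$, and any two paths in the cube with the same endpoints
are homotopic.

Let $S\subset I$ and $i\in I\setminus S$. A \emph{$\phi$-room} for $(S,i)$
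is an isometry $V:\C^L\to\ell^2(I\setminus(S\cup\{i\}))$. A
\emph{$\psi$-room} is an isometry $V:\C^L\to\ell^2(S)$. A subset of size
$L$ of either index set, with an enumeration, gives a \emph{coordinate
room}. For a room $V$, define an isometry $W:\C\oplus\C^L\to\ell^2(I)$ by
$W(\lambda\oplus\xi)=\lambda\delta_i+V\xi$. The projection $WW^*$ commutes
with $e_S$ and with $e_{S\cup\{i\}}$. If $V$ is a $\phi$-room, the formula
$$
a\mapsto W h_t(a)W^*+(1-WW^*)\theta_S(a),\qquad t\in[0,1],
$$
defines a path of unital homomorphisms from $\theta_S$ to
$\theta_{S\cup\{i\}}$. If $V$ is a $\psi$-room, so does the same formula
with $h'$ in place of $h$. We call these paths the \emph{moves} for
$(S,i)$. If $|I|\ge2L$, then every pair $(S,i)$ has a coordinate room, and
hence a move.

\smallskip
\emph{Claim 1. Any two moves for $(S,i)$ are equivalent.}

The space of isometries from $\C^L$ into a given finite dimensional complex
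Hilbert space is path connected, and the endpoints of a move do not depend
on the room. So the claim holds for two rooms of the same type.

It remains to compare a $\phi$-room with a $\psi$-room. By what was just
said, we may take coordinate rooms $U\subset I\setminus(S\cup\{i\})$ and
$U'\subset S$. By (\ref{c2}), the move with room $U'$ has three stages. The
first is $\bar g$ in the block $U'$, which leads from $\theta_S$ to
$\theta_{S\setminus U'}$. The second is the move for $(S\setminus U',i)$
with $\phi$-room $U'$. The third is $g$ in the block $U'$. Now $U$ is also
a $\phi$-room for $(S\setminus U',i)$, so we may replace the second stage
by the move with room $U$. This takes place in the block $\{i\}\cup U$,
which is orthogonal to $U'$. By $(*)$ we may interchange the first two
stages, and then $\bar g$ and $g$ cancel. What remains is the move for
$(S,i)$ with room $U$. This proves Claim 1.

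\smallskip
A \emph{monotone path} is a path from $\theta_\emptyset$ to $\theta_I$
obtained by ordering $I$ and adding its elements to $S$ one at a time,
each by a move.

\smallskip
\emph{Claim 2. If $|I|\ge4L+1$, then any two monotone paths are
equivalent.}

By Claim 1, the equivalence class depends only on the ordering of $I$. So
it suffices to interchange two consecutive elements $i$ and $j$. Let $S$ be
the set of elements which precede them. Since $|I\setminus\{i,j\}|\ge4L-1$,
one of the sets $S$ and $I\setminus(S\cup\{i,j\})$ has at least $2L$
elements. Choose two disjoint coordinate rooms in that set, one for $i$ and
one for $j$. Each is a room whether or not the other element has already
been added to $S$. The two moves take place in orthogonal blocks, and $(*)$
proves Claim 2.

\smallskip
Now put $p=2L+1$, $q=2L+2$, $I_1=\{1,\dots,p\}$, $I_2=\{1,\dots,q\}$ and
$I=I_1\times I_2$. Then $M_I=M_p\otimes M_q$ and $|I|\ge4L+1$. Choose
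monotone paths $P_1$ for $I_1$ and $P_2$ for $I_2$ which use coordinate
rooms.

Consider a move of $P_1$, say for $(S,i)$ with room $U$. After tensoring
with $1_q$, it consists of $q$ copies of $h$ (or of $h'$) running
simultaneously in the orthogonal blocks $(\{i\}\cup U)\times\{j\}$,
$j\in I_2$. By $(*)$ we may run them one after another. The $j$-th of them
is then a move in $I$ which adds $(i,j)$ and has room $U\times\{j\}$. Hence
$P_1\otimes1_q$ is equivalent to a monotone path for $I$. The same is true
of $1_p\otimes P_2$. By Claim 2 these two paths are equivalent.

Thus there is a continuous family of unital homomorphisms
$H_{r,t}:A\to C\otimes M_p\otimes M_q$, $(r,t)\in[0,1]^2$, such that
$$
H_{r,0}=\phi\otimes1,\quad H_{r,1}=\psi\otimes1,\quad
H_{0,t}(A)\subset C\otimes M_p\otimes 1,\quad
H_{1,t}(A)\subset C\otimes1\otimes M_q .
$$
For each $t$, the function $r\mapsto H_{r,t}(a)$ lies in
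$C\otimes Z_{p,q}$. So $\phi\otimes 1\simeq\psi\otimes1$ as maps into
$C\otimes Z_{p,q}$. Since $p$ and $q$ are coprime, \ref{Z}(1) finishes the
proof.
\end{proof}

We now apply the theorem to a universal example.

\begin{NN}\label{DR}
For $R\ge1$, let $D_R$ be the \CA\ of all $f\in C([0,1],M_{R+1})$ for which
there are scalars $b(f)$ and $c(f)$ with
$$
f(0)=\diag(c(f),c(f),\dots,c(f))\quad\text{and}\quad
f(1)=\diag(b(f),c(f),\dots,c(f)).
$$
Then $D_R$ is unital and nuclear, and $b$ and $c$ are characters of $D_R$.

For a \CA\ $C$, the tensor product $D_R\otimes C$ consists of all
$F\in C([0,1],M_{R+1}(C))$ such that
\begin{equation}\label{d1}
F(0)=\diag(x,x,\dots,x)\quad\text{and}\quad F(1)=\diag(y,x,\dots,x)
\end{equation}
for some $x,y\in C$. Indeed, such an $F$ is the sum of $1\otimes x$, the
function $t\mapsto te_{11}\otimes(y-x)$, and a function which vanishes at
both endpoints. We have $x=(c\otimes\id)(F)$ and $y=(b\otimes\id)(F)$.
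\end{NN}

\begin{cor}\label{Lambda}
For each $R\ge1$ there is a unital homomorphism
$$
\Lambda_R:D_R\to C([0,1],M_2\otimes\JS)
$$
such that, for all $f\in D_R$,
$$
\Lambda_R(f)(0)=\diag(c(f),c(f))\otimes1\quad\text{and}\quad
\Lambda_R(f)(1)=\diag(b(f),c(f))\otimes1 .
$$
\end{cor}

\begin{proof}
The point evaluations of $D_R$ form a path from $c\oplus Rc$ to
$b\oplus Rc$. Put $\phi=c\oplus c$ and $\psi=b\oplus c$. Each of $R\phi$
and $R\psi$ contains $Rc$ as a direct summand. So (\ref{c1}) holds, and
\ref{canc} applies with $C=M_2$.
\end{proof}

\section{From asymptotic unitary equivalence to homotopy}

We regard a unitary $u\in M_n(B)$ also as the unitary $u\oplus1$ in any
larger matrix algebra over $B$, and in $1+B\otimes\K$.

\begin{lem}\label{fin}
Let $B$ be a unital \CA\ and let $(v_s)_{s\ge0}$ be a continuous path of
unitaries in $1+B\otimes\K$. Then there are a continuous path of unitaries
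$(u_s)_{s\ge0}$ in $1+B\otimes\K$ and positive integers $n_1,n_2,\dots$
such that $n_k$ divides $n_{k+1}$,
$$
u_s\in M_{n_k}(B)\ \text{ for } s\le k,\qquad\text{and}\qquad
\lim_{s\to\infty}\|u_s-v_s\|=0 .
$$
\end{lem}

\begin{proof}
Let $p_m$ be the unit of $M_m(B)\subset B\otimes\K$. By compactness there
are $m_1<m_2<\cdots$ such that $(1-p_{m_k})(v_s-1)$ and
$(v_s-1)(1-p_{m_k})$ have norm less than $1/(4k)$ for $s\in[0,k]$. For
$s\in[k-1,k]$, put
$$
d_s=(k-s)p_{m_k}+(s-k+1)p_{m_{k+1}}\quad\text{and}\quad
x_s=1+d_s(v_s-1)d_s .
$$
Then $x_s$ is continuous in $s$, and $\|x_s-v_s\|<1/(2k)$ on $[k-1,k]$. So
$x_s$ is invertible. Take $u_s=x_s|x_s|^{-1}$, and choose $n_k\ge m_{k+1}$
with $n_k$ dividing $n_{k+1}$.
\end{proof}

\begin{thm}\label{exact}
Let $A$ and $B$ be unital \CA s and let $\phi,\psi:A\to B$ be unital
homomorphisms. Suppose that there is a continuous path of unitaries
$(v_s)_{s\ge0}$ in $1+B\otimes\K$ which satisfies {\rm(\ref{asy})}. Then
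there are an integer $n\geq 2$ and a unitary $w\in M_n(B)$ such that
$$
n\phi\otimes1_\JS\ \simeq\
\big(\Ad w\circ(\psi\oplus(n-1)\phi)\big)\otimes1_\JS
$$
as maps from $A$ to $M_n(B)\otimes\JS$.
\end{thm}

\begin{proof}
Let $u_s$ and $n_k$ be as in \ref{fin}. For $a\in A$ and $k\ge1$, put
$$
\delta_k(a)=\sup_{s\ge k}
\|u_s(\psi\oplus\phi^\infty)(a)u_s^*-\phi^\infty(a)\| .
$$
Then $\delta_k(a)$ decreases to $0$ as $k\to\infty$. Whenever
$u_s\in M_n(B)$, define
$$
\beta_{s,n}=\Ad u_s\circ(\psi\oplus(n-1)\phi):A\to M_n(B).
$$
We have $\beta_{s,n+1}=\beta_{s,n}\oplus\phi$ and
\begin{equation}\label{e1}
\|\beta_{s,n}(a)-(n\phi)(a)\|\le\delta_k(a)\quad\text{if } s\ge k .
\end{equation}

Let $E_k=\bigotimes_{j\ge k}\JS$, so that $E_k=\JS\otimes E_{k+1}$. Let
$\mathcal P_k$ be the set of unital completely positive maps
$$
\omega:A\to C([0,1],M_{2n_k}(B)\otimes E_k)
$$
whose endpoints at $0$ and $1$ are $2n_k\phi\otimes1$ and
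$\beta_{k,2n_k}\otimes1$, respectively. We must find a multiplicative
element of $\mathcal P_1$. In every matrix size we write $\tilde\phi(a)$
for the constant function $\diag(\phi(a),\dots,\phi(a))\otimes1$.

We first define maps $T_k:\mathcal P_{k+1}\to\mathcal P_k$. Let
$\omega\in\mathcal P_{k+1}$. Its second endpoint is
$\beta_{k+1,2n_{k+1}}\otimes1$. Let $\hat\omega$ be the concatenation of
$\omega$ with the path of homomorphisms $\beta_{s,2n_{k+1}}\otimes1$, where
$s$ runs from $k+1$ down to $k$. Put
$$
R=2n_{k+1}/n_k-1\quad\text{and}\quad C=M_{n_k}(B)\otimes E_{k+1} .
$$
Then $\hat\omega(a)\in C([0,1],M_{R+1}(C))$. Since
$\beta_{k,2n_{k+1}}=\beta_{k,n_k}\oplus R(n_k\phi)$, this function
satisfies (\ref{d1}) with
$$
x=(n_k\phi)(a)\otimes1\quad\text{and}\quad y=\beta_{k,n_k}(a)\otimes1 .
$$
So $\hat\omega$ is a unital completely positive map from $A$ to
$D_R\otimes C$. Define
$$
T_k\omega=(\Lambda_R\otimes\id_C)\circ\hat\omega ,
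$$
where we identify $M_2\otimes\JS\otimes C$ with $M_{2n_k}(B)\otimes E_k$.
By \ref{Lambda}, the endpoints of $T_k\omega(a)$ are $\diag(x,x)\otimes1$
and $\diag(y,x)\otimes1$. Hence $T_k\omega\in\mathcal P_k$.

The map $\Lambda_R\otimes\id_C$ is a homomorphism, and so it is
contractive. Since $\Lambda_R$ is unital, it sends $\tilde\phi(a)$ to
$\tilde\phi(a)$. The path appended to $\omega$ is multiplicative, does not
depend on $\omega$, and satisfies (\ref{e1}). Therefore, for
$\omega,\omega'\in\mathcal P_{k+1}$ and $a,a'\in A$,
\begin{align}
\|T_k\omega(a)-\tilde\phi(a)\|
 &\le\max\{\|\omega(a)-\tilde\phi(a)\|,\ \delta_k(a)\},\label{e2}\\
\|T_k\omega(a)-T_k\omega'(a)\|&\le\|\omega(a)-\omega'(a)\|,\label{e3}\\
\|T_k\omega(aa')-T_k\omega(a)\,T_k\omega(a')\|
 &\le\|\omega(aa')-\omega(a)\omega(a')\|.\label{e4}
\end{align}

Let $\ell_m\in\mathcal P_m$ be the straight line path between the two
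prescribed endpoints. By (\ref{e1}),
$\|\ell_m(a)-\tilde\phi(a)\|\le\delta_m(a)$. It follows that
\begin{equation}\label{e5}
\|\ell_m(aa')-\ell_m(a)\ell_m(a')\|\le
\delta_m(aa')+\delta_m(a)\|a'\|+\|a\|\delta_m(a').
\end{equation}
For $k<m$, put
$$
\omega_{k,m}=T_kT_{k+1}\cdots T_{m-1}\ell_m\in\mathcal P_k .
$$
By (\ref{e2}) and the monotonicity of $\delta_k(a)$, we have
$\|\omega_{k,m}(a)-\tilde\phi(a)\|\le\delta_k(a)$. If $1<m<m'$, then
$\omega_{1,m'}=T_1\cdots T_{m-1}\omega_{m,m'}$. So (\ref{e3}) gives
$$
\|\omega_{1,m}(a)-\omega_{1,m'}(a)\|\le
\|\ell_m(a)-\omega_{m,m'}(a)\|\le2\delta_m(a).
$$
Hence $\omega_{1,m}(a)$ converges in norm for each $a\in A$. The limit map
$\omega$ belongs to $\mathcal P_1$. By (\ref{e4}) and (\ref{e5}) it is
multiplicative. Since $E_1\cong\JS$, the theorem holds with $n=2n_1$ and
$w=u_1$.
\end{proof}

\section{Homotopy of homomorphisms}

\begin{thm}\label{MT1}
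Let $A$ be a unital separable nuclear \CA, let $B$ be a unital $\JS$-stable
\CA, and let $\phi,\psi:A\to B$ be full unital homomorphisms. Then
$$
[\phi]=[\psi]\quad\text{in}\quad KK(A,B)
$$
if and only if there is a unitary $v\in B$ such that
$\phi\simeq\Ad v\circ\psi$. If $K_1(B)=0$, one may take $v=1$.
\end{thm}

\begin{proof}
The ``if'' part holds because $KK$ is invariant under homotopy and under
inner automorphisms.

Suppose that $[\phi]=[\psi]$. By \ref{DE}, \ref{exact} and \ref{Z}(3),
there are $n$ and a unitary $w\in M_n(B)$ with
$$
n\phi\simeq\Ad w\circ(\psi\oplus(n-1)\phi).
$$
By \ref{Z}(2), there is a unitary $v\in B$ with $[v]=[w]$ in $K_1(B)$. If
$K_1(B)=0$, we take $v=1$. For all large $R$, the unitaries $w\oplus1$ and
$v\oplus1$ are homotopic in $M_{R+1}(B)$. We add copies of $\phi$ to both
sides, and replace $\psi$ by $\Ad v\circ\psi$, which is again full and has
the same $KK$-class. Then, for all large $R$,
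\begin{equation}\label{m1}
\phi\oplus R\phi\simeq\psi\oplus R\phi .
\end{equation}
It remains to show that $\phi\simeq\psi$.

The same argument with $\phi$ and $\psi$ interchanged gives a unitary
$z\in B$ such that $\psi\oplus R\psi\simeq(\Ad z\circ\phi)\oplus R\psi$ for
all large $R$. Fix an $R$ for which both relations hold. Conjugate the
second one by $z^*\oplus1$ and put $\psi'=\Ad z^*\circ\psi$. We obtain
\begin{equation}\label{m2}
\phi\oplus R\psi\simeq\psi'\oplus R\psi .
\end{equation}
Applying (\ref{m2}) $R$ times gives $R\phi\oplus R\psi\simeq R\psi'\oplus
R\psi$. Together with (\ref{m1}), this yields
$$
\phi\oplus R\psi'\oplus R\psi\ \simeq\ \phi\oplus R\phi\oplus R\psi\
\simeq\ \psi\oplus R\phi\oplus R\psi\ \simeq\
\psi\oplus R\psi'\oplus R\psi .
$$
Conjugating this homotopy by $1\oplus\diag(z,\dots,z)\oplus1$, we get
\begin{equation}\label{m3}
\phi\oplus2R\psi\simeq\psi\oplus2R\psi .
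\end{equation}
By (\ref{m1}) and (\ref{m3}), the hypothesis of \ref{canc} holds with $2R$
in place of $R$. So $\phi\otimes1_\JS\simeq\psi\otimes1_\JS$, and
$\phi\simeq\psi$ by \ref{Z}(3).
\end{proof}

\begin{rem}
The unitary $v$ cannot be omitted in general. Let $D$ be a unital
$\JS$-stable \CA\ with $K_1(D)\cong\Z$, let $B=M_2(D)$, and let
$\phi:M_2\to B$ be the obvious inclusion. Homotopic unital homomorphisms
from $M_2$ are conjugate by a unitary which is connected to $1$. So if
$\Ad v\circ\phi\simeq\phi$, then $v$ is homotopic to a unitary which
commutes with $\phi(M_2)$. Such a unitary has the form $\diag(y,y)$, and
hence $[v]\in2K_1(B)$. By \ref{Z}(2), not every $v$ has this property.
\end{rem}

\begin{cor}\label{KKeq}
Let $A$ and $B$ be unital separable simple nuclear $\JS$-stable \CA s. A
unital homomorphism $\phi:A\to B$ is a homotopy equivalence if and only if
there is a unital homomorphism $\psi:B\to A$ such that
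$[\psi\circ\phi]=[\id_A]$ and $[\phi\circ\psi]=[\id_B]$ in $KK$.
\end{cor}

\begin{proof}
Suppose that $\psi$ is a homotopy inverse of $\phi$. Then
$\psi(1)=\psi(\phi(1))$ is a projection homotopic to $1$. So $\psi$ is
unital, and the two equalities hold.

Conversely, by \ref{MT1}, both $\psi\circ\phi$ and $\phi\circ\psi$ are
homotopic to inner automorphisms. So $\phi$ has a left and a right inverse
up to homotopy.
\end{proof}

\section{Homotopy equivalence}

The existence theorem \ref{class}(1) prescribes the map on $K$-theory, but
not the $\Ext$ part of the $KK$-class. The next lemma gets around this.

\begin{lem}\label{endo}
Let $A$ be a finite classifiable \CA\ and let $\theta:A\to A$ be a unital
homomorphism which induces the identity on $K_0(A)$ and on $K_1(A)$. Then
$\theta$ is a homotopy equivalence.
\end{lem}

\begin{proof}
By the UCT \cite{RS}, $[\theta]=[\id_A]+x$, where $x$ lies in the subgroup
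$$
N=\Ext(K_0(A),K_1(A))\oplus\Ext(K_1(A),K_0(A))
$$
of $KK(A,A)$. The UCT is natural in both variables. So composition with an
endomorphism of $A$, on either side, acts on $N$ through the induced maps
on $K_*(A)$.

By \ref{class}(2), there is an automorphism $\sigma$ of $A$ which induces
$\id$ on $K_0(A)$, $-\id$ on $K_1(A)$ and $\id$ on $T(A)$. Conjugation by
$\sigma$ acts as $-1$ on each of the two summands of $N$. Hence
$\theta'=\sigma\circ\theta\circ\sigma^{-1}$ satisfies
$$
[\theta']=[\id_A]-x .
$$
Both $\theta$ and $\theta'$ induce the identity on $K_*(A)$, so composition
with either of them fixes $x$. Therefore
$$
[\theta'\circ\theta]=[\theta']+x=[\id_A]\quad\text{and}\quad
[\theta\circ\theta']=[\theta]-x=[\id_A].
$$
Now apply \ref{KKeq}.
\end{proof}

\begin{thm}\label{MT2}
Let $A$ and $B$ be finite classifiable \CA s.

{\rm(1)} A unital homomorphism $\phi:A\to B$ is a homotopy equivalence if
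and only if $\phi_{*0}$ and $\phi_{*1}$ are isomorphisms and there is a
continuous affine map $T(A)\to T(B)$ compatible with $\phi_{*0}^{-1}$.

{\rm(2)} $A$ and $B$ are homotopy equivalent if and only if there are
isomorphisms $\alpha_i:K_i(A)\to K_i(B)$ $(i=0,1)$ with
$\alpha_0([1_A])=[1_B]$, and continuous affine maps
$$
\gamma:T(B)\to T(A)\quad\text{and}\quad\gamma':T(A)\to T(B)
$$
compatible with $\alpha_0$ and $\alpha_0^{-1}$, respectively. In that case
there is a homotopy equivalence which induces $\alpha_0$, $\alpha_1$ and
$\gamma$.
\end{thm}

\begin{proof}
Let $\phi:A\to B$ and $\psi:B\to A$ be homotopy inverse to each other. Then
$\psi(\phi(1))=1$ and $\phi(\psi(1))=1$, so both maps are unital. They
induce mutually inverse maps on $K$-theory, and the maps which they induce
on traces are compatible with these. This proves the ``only if'' parts of
(1) and (2).

Suppose that $\phi$ satisfies the condition in (1). By \ref{class}(1),
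there is a unital homomorphism $\psi:B\to A$ with
$\psi_{*i}=\phi_{*i}^{-1}$ for $i=0,1$. By \ref{endo}, both $\psi\circ\phi$
and $\phi\circ\psi$ are homotopy equivalences. So $\phi$ has a left and a
right inverse up to homotopy, and is a homotopy equivalence.

Given the data in (2), use \ref{class}(1) to find a unital homomorphism
$\phi$ which induces $\alpha_0$, $\alpha_1$ and $\gamma$. Then apply (1).
\end{proof}

\begin{cor}\label{C1}
Let $A$ and $B$ be finite classifiable \CA s. Suppose that $r_A$ and $r_B$
have continuous affine sections. Then $A$ and $B$ are homotopy equivalent
if and only if
\begin{equation}\label{ord}
(K_0(A),K_0(A)_+,[1_A],K_1(A))\cong(K_0(B),K_0(B)_+,[1_B],K_1(B)).
\end{equation}
The sections exist whenever the state spaces of the $K_0$-groups are finite
dimensional simplices, and in particular when these groups have a unique
state.
\end{cor}

\begin{proof}
Clearly (\ref{ord}) is necessary. Let $(\alpha_0,\alpha_1)$ be an
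isomorphism as in (\ref{ord}), and let
$\alpha_0^*:S(K_0(B))\to S(K_0(A))$ be the induced affine homeomorphism. If
$s_A$ and $s_B$ are the sections, apply \ref{MT2} with
$$
\gamma=s_A\circ\alpha_0^*\circ r_B\quad\text{and}\quad
\gamma'=s_B\circ(\alpha_0^*)^{-1}\circ r_A .
$$
If $S(K_0(A))$ is a finite dimensional simplex, a section is obtained by
choosing a trace over each vertex.
\end{proof}

Thus a finite classifiable \CA\ $A$ is homotopy equivalent to $\JS$ if and
only if $(K_0(A),[1_A],K_1(A))\cong(\Z,1,0)$. By \ref{class}(3), every
non-empty metrizable Choquet simplex is the trace simplex of such an
algebra. In particular, the assumption that projections separate traces
cannot be removed from the homotopy rigidity theorem of \cite{S}.

\begin{cor}\label{C2}
Let $A$ be a finite classifiable \CA. Then $A$ is homotopy equivalent to a
unital simple infinite dimensional AF-algebra if and only if $K_1(A)=0$,
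$K_0(A)$ is a non-cyclic dimension group, and $r_A$ has a continuous affine
section.
\end{cor}

\begin{proof}
The unital simple infinite dimensional AF-algebras $B$ are classifiable
\cite{JS}. Their ordered $K_0$-groups are exactly the non-cyclic countable
simple dimension groups, with any order unit \cite{EHS}, and $r_B$ is an
affine homeomorphism. So the conditions are sufficient by \ref{C1}.
Conversely, if $A$ is homotopy equivalent to such a $B$, then (\ref{ord})
holds. With $\alpha_0$ and $\gamma$ as in \ref{MT2}, the map
$\gamma\circ r_B^{-1}\circ(\alpha_0^*)^{-1}$ is a section of $r_A$.
\end{proof}

The condition on traces in \ref{MT2} cannot be replaced by a condition on
the order of $K_0$, as we now show.

\begin{prop}\label{EX}
There are continuum many finite classifiable \CA s, no two of which are
homotopy equivalent, which all have the same ordered group $K_0=\Z^3$ with
the same order unit, have $K_1=0$, and have the same trace simplex.
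\end{prop}

\begin{proof}
Let $G=\Z^3$, with order unit $u=(1,0,0)$ and positive cone
$$
G_+=\{0\}\cup\{(l,m,n):l>\sqrt{m^2+n^2}\}.
$$
This is a simple weakly unperforated ordered group. Its states are the maps
$(l,m,n)\mapsto l+m\,{\rm Re}\,z+n\,{\rm Im}\,z$ with $|z|\le1$. So we
identify $S(G)$ with the closed unit disk. Let $\Delta$ be the simplex of
Borel probability measures on $[0,1]$. For $\zeta\in\T$, define a
continuous affine surjection $r_\zeta:\Delta\to S(G)$ by
$$
r_\zeta(\mu)=\int_0^1\zeta e^{2\pi it}\,d\mu(t).
$$
By \ref{class}(3), there is a finite classifiable \CA\ $A_\zeta$ with
invariant $(G,u,0,\Delta,r_\zeta)$.

Suppose that $A_\zeta$ and $A_\xi$ are homotopy equivalent. Then there are
an automorphism $\alpha_0$ of $(G,G_+,u)$ and a continuous affine map
$\gamma:\Delta\to\Delta$ with
$$
r_\zeta\circ\gamma=g\circ r_\xi,\qquad\text{where } g=\alpha_0^* .
$$
The map $g$ is an affine bijection of the disk with integer coefficients.
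It is therefore given by an orthogonal integer matrix, and there are only
eight of these.

We claim that $g(\xi)=\zeta$. If not, there is $t_0\in(0,1)$ with
$g(\xi e^{2\pi it_0})=\zeta$. Let $\delta_t$ denote the point mass at $t$.
For $t\ne t_0$, the point $r_\zeta(\gamma(\delta_t))=g(\xi e^{2\pi it})$ is
an extreme point of the disk different from $\zeta$. Hence
$\gamma(\delta_t)=\delta_{s(t)}$, where $s(t)$ is the unique point of
$(0,1)$ with $\zeta e^{2\pi is(t)}=g(\xi e^{2\pi it})$. As $t\to t_0$, the
point $s(t)$ tends to $0$ from one side of $t_0$ and to $1$ from the other.
This contradicts the continuity of $\gamma$, and the claim follows.

So each homotopy type contains $A_\zeta$ for at most eight values of
$\zeta$.
\end{proof}

\section{Concluding remarks}

\begin{NN}
A classifiable \CA\ which is not finite is a Kirchberg algebra. It has no
tracial state, so it is not homotopy equivalent to a finite classifiable
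one. By the Kirchberg--Phillips theorem \cite{P}, two such algebras are
homotopy equivalent only if they are isomorphic. Together with \ref{MT2},
this gives the homotopy classification of all classifiable \CA s in the
sense of \ref{class}. We have not treated non-unital algebras.
\end{NN}

\begin{NN}
Theorem \ref{MT1} says that $KK$ is a complete invariant, but it does not
describe which classes occur. Let $A$ and $B$ be finite and classifiable,
and suppose that $K_*(A)$ is free or that $K_*(B)$ is divisible. Then the
$\Ext$ term in the UCT vanishes. By \ref{MT1} and \ref{class}(1), the
unital homomorphisms $A\to B$, up to homotopy and inner automorphisms,
correspond bijectively to the unit-preserving maps $K_*(A)\to K_*(B)$ which
admit a compatible map $T(B)\to T(A)$. We do not determine which $\Ext$
components occur in general. Lemma \ref{endo} makes this unnecessary for
\ref{MT2}.
\end{NN}

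\begin{NN}
Nuclearity and fullness enter the proof of \ref{MT1} only through \ref{DE}.
So the conclusion holds for any unital \CA\ $A$ and any pair of unital
homomorphisms into a unital $\JS$-stable \CA\ for which (\ref{asy}) can be
solved in both orders. The homotopy is obtained as a uniform limit of paths
which are subdivided more and more finely, and the proof gives no bound on
its length.
\end{NN}

\end{document}
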